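# Horocycles and the holomorphic rigidity of Teichmüller spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the identity is isolated among the holomorphic self-maps of any Teichmüller space of finite dimension at least two. Such a space is therefore not holomorphically contractible. It is not biholomorphic to a starlike domain, or to a bounded domain with $C^0$ boundary, and all its proper holomorphic self-maps are automorphisms. The proof rescales a hypothetical deformation of the identity to a horocyclic vector field of Miyachi, Ohshika and Papadopoulos. By a separate horoball argument, we prove that the Carathéodory and Teichmüller metrics differ on the universal Teichmüller space, and on the six other spaces for which this was open.

## 1. Results

Let $\mathcal T=\mathcal T_{g,n}$ have dimension $N=3g-3+n\ge2$. Give $\mathrm{Hol}(\mathcal T,\mathcal T)$ the topology of locally uniform convergence.

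**Previous results.** Royden [R] and Earle–Kra [EK] determined $\mathrm{Aut}(\mathcal T)$, which is discrete. Markovic [M], with the extension in [GM], proved that the Carathéodory and Teichmüller metrics of $\mathcal T$ differ. Hence $\mathcal T$ is not biholomorphic to a convex domain. A bounded realization of $\mathcal T$ cannot have $C^2$ boundary or a locally strictly convex boundary point [GS], and cannot be locally convex at a local peak point [LPW]. Non-starlikeness has been studied for one particular realization, the Bers embedding; see [K3].

Our main theorem extends Royden's discreteness from automorphisms to all holomorphic maps near them.

**Theorem A.** *Every automorphism of $\mathcal T$ is an isolated point of $\mathrm{Hol}(\mathcal T,\mathcal T)$.*

**Corollary.**

1. *$\mathcal T$ is not holomorphically contractible: no continuous path in $\mathrm{Hol}(\mathcal T,\mathcal T)$ joins the identity to a constant.*
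2. *Every continuous one-parameter semigroup of holomorphic self-maps of $\mathcal T$ is trivial.*
3. *$\mathcal T$ is not biholomorphic to any starlike domain in $\mathbb C^N$, bounded or not.*
4. *For each $X\in\mathcal T$ there is $\kappa<1$ such that a holomorphic self-map $f$ fixing $X$ is either an automorphism or satisfies $|\det df_X|\le\kappa$.*

Parts 1–3 are immediate. If part 4 failed, a sequence of non-automorphisms would converge to a map fixing $X$ with $|\det df_X|=1$. That map is an automorphism by the Cartan–Carathéodory theorem, contradicting Theorem A.

The holomorphic contractibility problem dates from the 1970s and goes back to Gorin; see [K1]. A positive answer for $\mathcal T_{0,n}$ is claimed in [K1, K2]. Part 1 contradicts that claim for every $n\ge5$. Part 3 strengthens Markovic's non-convexity theorem, with an independent proof.

Theorem A has two further consequences. The first is the analogue of Alexander's theorem for the ball.

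**Theorem B.** *Every proper holomorphic map between Teichmüller spaces of the same finite dimension $N\ge2$ is biholomorphic.*

Call $p\in\partial\Omega$ a *graph point* of a domain $\Omega\subset\mathbb C^N$ if, in some real affine coordinates, $\Omega$ agrees near $p$ with the region above the graph of a continuous function.

**Theorem C.** *Let $\Omega\subset\mathbb C^N$ be a bounded domain biholomorphic to $\mathcal T$. Almost every Teichmüller ray converges to a point of $\partial\Omega$ that is not a graph point. In particular, $\Omega$ does not have $C^1$, Lipschitz or $C^0$ boundary.*

This does not settle the conjecture of [GS] that no boundary point at all is locally convex.

Our last result concerns infinite dimensions. Lin and Markovic [LM] proved that the Carathéodory and Teichmüller metrics differ on every Teichmüller space of dimension at least two, with seven possible exceptions, which they left open. These are the disc with at most two punctures, and the annulus and three-holed sphere with at most one puncture.

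**Theorem D.** *The two metrics differ on these seven spaces, in particular on the universal Teichmüller space. Hence they differ on every Teichmüller space of dimension at least two.*

**Outline of Theorem A.** If the identity is not isolated, there is a nonzero holomorphic vector field that does not expand distances. Its component along almost every Teichmüller ray has a nonzero normalized limit. Translating by suitable mapping classes and rescaling, we obtain a holomorphic vector field proportional to a horocyclic field of [MOP]. The horocyclic flow is complete, which contradicts Royden's theorem.

Rescaling by automorphisms goes back to Wong, Rosay and Frankel. Fatou's theorem was combined with ergodicity in [GS].

## 2. Background

We use the following standard facts.

**Complex geometry.** We regard $\mathcal T$ as a bounded domain in $\mathbb C^N$ (Bers). The Teichmüller distance $d$ is complete and equals the Kobayashi distance [R]. Its open balls $B(X,R)$ are cells. The mapping class group $\mathrm{Mod}$ acts properly discontinuously.

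Completeness gives tautness: if $f_k:B(X,R_k)\to\mathcal T'$ are holomorphic maps to a finite-dimensional Teichmüller space, $R_k\to\infty$, and $f_k(X)$ stays in a compact set, then a subsequence converges to a holomorphic map $\mathcal T\to\mathcal T'$.

**Extremal length.** Cotangent vectors are integrable holomorphic quadratic differentials $q$, with base point $\pi q$ and pairing $\langle[\mu],q\rangle=\int\mu q$. Write $q=du^2$ locally, with $u=x+iy$. The horizontal and vertical measured foliations are $h(q)=|dy|$ and $v(q)=|dx|$. They determine $q$ [GaM], and $i(h(q),v(q))=\|q\|$.

Let $\mathcal{MF}$ be the space of nonzero measured foliations. For $\lambda\in\mathcal{MF}$ and $X\in\mathcal T$ there is a unique $q_{\lambda,X}$ on $X$ with *horizontal* foliation $\lambda$, and it is continuous in $(\lambda,X)$ [HM]. This is the negative of the differential so denoted in [MOP]. The function $\mathrm{Ext}_\lambda(X)=\|q_{\lambda,X}\|$ is $C^1$ in $X$. Gardiner's formula, quasiconformal distortion and Minsky's inequality give
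$$d\,\mathrm{Ext}_\lambda=2\,\mathrm{Re}\langle\,\cdot\,,q_{\lambda,X}\rangle,\tag{1}$$
$$\mathrm{Ext}_\lambda(Y)\le e^{2d(X,Y)}\mathrm{Ext}_\lambda(X),\qquad i(\lambda,\mu)^2\le \mathrm{Ext}_\lambda(X)\,\mathrm{Ext}_\mu(X).\tag{2}$$

**Dynamics** [Ma, V]. The manifold $\mathcal{MF}$ has dimension $2N$. It carries the Thurston measure $m$, a $\mathrm{Mod}$-invariant Radon measure of full support with $m(sA)=s^{2N}m(A)$.

Let $\mathcal Q^1$ be the bundle of unit-area differentials, with geodesic flow $g_t:(x,y)\mapsto(e^tx,e^{-t}y)$. The Masur–Veech measure on $\mathcal Q^1$ is invariant under $g_t$ and rotations. In the coordinates $(h(q),[v(q)])\in\mathcal{MF}\times\mathcal{PMF}$ it lies in the product measure class. On $\mathcal Q^1/\mathrm{Mod}$ it is finite and $g_t$-ergodic.

For almost every $q$, the foliation $v(q)$ is filling and uniquely ergodic. Then $i(v(q),\eta)=0$ only if $\eta$ is a multiple of $v(q)$.

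Call $q$ *principal* if its zeros are simple and it has a simple pole at each puncture. Fix a principal $q_*\in\mathcal Q^1$ without horizontal saddle connections, and put
$$o=\pi q_*,\qquad \lambda_*=h(q_*).$$
The foliation $\lambda_*$ admits no Whitehead move, so $q_{\lambda_*,X}$ is principal for every $X$.

**Teichmüller discs.** For $q\in\mathcal Q^1$ and $|z|<1$, put $q_z=(du+z\,d\bar u)^2$. This is a holomorphic curve in the cotangent bundle, lying over the Teichmüller disc of $q$. Directly from the definitions,
$$g_t(e^{i\theta}q)=\frac{e^{i\theta}q_z}{1-|z|^2},\qquad z=e^{-i\theta}\tanh t.\tag{3}$$

Apply the theorems of Fatou and Riesz on each disc and use rotation invariance. It follows that a bounded holomorphic function on $\mathcal T$ has a limit along almost every ray $\pi g_tq$. This limit is almost everywhere nonzero unless the function vanishes identically.

## 3. From limits along rays to constant limits

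**Proposition 1.** *For each $\lambda\in\mathcal{MF}$, let $\Phi_\lambda:\mathcal T\to\mathbb C^r$ be continuous. Suppose that*
$$L(q)=\lim_{t\to\infty}\Phi_{h(q)}(\pi g_tq)$$
*exists for all $q$ in a set $G\subset\mathcal Q^1$ of positive measure. Then there are $q\in G$ and $\gamma_k\in\mathrm{Mod}$ such that, with $\lambda=h(q)$:*

* *$\gamma_k^{-1}[\lambda]\to[\lambda_*]$ in $\mathcal{PMF}$;*
* *for every $X\in\mathcal T$ there are $X_k\to X$ with $\Phi_\lambda(\gamma_kX_k)\to L(q)$.*

*If all the $\Phi_\lambda$ equal one bounded holomorphic map $\Phi$, then $\Phi\circ\gamma_k\to L(q)$ locally uniformly.*

*Proof.* The last assertion follows from the others by equicontinuity.

**Step 1: measures on $\mathcal T$.** Put
$$\Theta_\lambda(X)=v\bigl(q_{\lambda,X}/\|q_{\lambda,X}\|\bigr).$$
This depends only on $[\lambda]$ and $X$, and
$$\mathrm{Ext}_{\Theta_\lambda(X)}(X)=1,\qquad i(\lambda,\Theta_\lambda(X))=\mathrm{Ext}_\lambda(X)^{1/2}.\tag{4}$$
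The map $([\lambda],X)\mapsto([\lambda],\Theta_\lambda(X))$ is continuous. It is injective because a differential is determined by its two foliations. By invariance of domain it is open.

Define $m_\lambda(A)=m(\Theta_\lambda(A))$, so that $m_\lambda(\gamma A)=m_{\gamma^{-1}\lambda}(A)$. For compact $K$ and nonempty open $O$,
$$\sup_\lambda m_\lambda(K)<\infty,\qquad \inf_\lambda m_\lambda(O)>0.\tag{5}$$
The first bound follows from the first identity in (4). The second follows from openness and the compactness of $\mathcal{PMF}$.

For fixed $\lambda$, the image of $\Theta_\lambda$ is an open cone. Let $P$ be its section $\{i(\lambda,\cdot)=1\}$. Each $\xi\in P$ determines $q(\xi)\in\mathcal Q^1$ with foliations $(\lambda,\xi)$. Put $X(\xi,t)=\pi g_tq(\xi)$, so that $\Theta_\lambda(X(\xi,t))=e^t\xi$. Then $(\xi,t)$ are global coordinates on $\mathcal T$, and
$$dm_\lambda=e^{2Nt}\,dt\,d\sigma(\xi)$$
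for a Radon measure $\sigma$ on $P$. The coordinate $t=\frac12\log\mathrm{Ext}_\lambda$ is $1$-Lipschitz.

**Step 2: a good set of rays.** By the theorems of Fubini, Birkhoff and Egorov, we can fix $\lambda$ and a compact $E\subset P$ with $\sigma(E)>0$ such that:

* for $\xi\in E$, we have $q(\xi)\in G$, the foliation $\xi$ is filling and uniquely ergodic, and the forward orbit of $q(\xi)$ equidistributes in $\mathcal Q^1/\mathrm{Mod}$;
* $\Phi_\lambda(X(\xi,t))\to L(q(\xi))$ uniformly on $E$.

In particular $L(q(\xi))$ is continuous on $E$. Put $\mathcal E=\{X(\xi,t):\xi\in E,\ t\in\mathbb R\}$. We will use the implication
$$\xi_j\in E,\quad \xi_j\to\xi,\quad \eta_j\in P,\quad i(\xi_j,\eta_j)\to0\quad\Longrightarrow\quad\eta_j\to\xi.\tag{6}$$
To see it, note that $i(\lambda,\eta_j)=1$ keeps $\eta_j$ away from zero. So every projective limit of $\eta_j$ has zero intersection with $\xi$, and therefore equals $[\xi]$. The normalization then gives $\eta_j\to\xi$.

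**Step 3: counting.** Fix $k\ge1$, and let $K$ be the closed ball of radius $k+1$ about $o$. Constants in this step may depend on $k$. Let $W$ be an open neighbourhood of $q_*$ with $\pi W\subset B(o,1)$ and with diameter less than $1/k$ in a fixed metric on $\mathcal Q^1$. Consider the finite set
$$\Gamma_s=\{\gamma\in\mathrm{Mod}: g_tq(\xi)\in\gamma W\text{ for some }\xi\in E,\ t\in[s,s+1]\}.$$

By equidistribution, there are $c>0$ and arbitrarily large $s$ for which
$$\{(\xi,t)\in E\times[s,s+1]:g_tq(\xi)\in\mathrm{Mod}\cdot W\}$$
has $\sigma\times dt$ measure at least $c$. The corresponding subset of $\mathcal T$ has $m_\lambda$-measure at least $ce^{2Ns}$, and it is covered by the sets $\gamma K$ with $\gamma\in\Gamma_s$. By (5), for these $s$,
$$\#\Gamma_s\ge c'e^{2Ns}.\tag{7}$$

Let $\gamma\in\Gamma_s$, with $(\xi,t)$ as in the definition. Any $X(\eta,t')\in\gamma K$ lies within distance $k+2$ of $X(\xi,t)$. By (2) and (4),
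$$|t-t'|\le k+2,\qquad i(\xi,\eta)\le e^{k+2-t-t'}\le e^{2(k+2-s)}.\tag{8}$$

Let $E'$ be an open neighbourhood of $E$ in $P$. By (6) and (8), for large $s$ all these sets $\gamma K$ lie in $\{\eta\in E',\ t'\le s+k+3\}$. They have bounded overlap, by proper discontinuity. Hence
$$\sum_{\gamma\in\Gamma_s}m_\lambda(\gamma K\setminus\mathcal E)\le Ce^{2Ns}\,\sigma(E'\setminus E),$$
with $C$ independent of $s$ and $E'$. We can make $\sigma(E'\setminus E)$ arbitrarily small. By (7), we can therefore choose $s\ge2k+2$ and $\gamma_k\in\Gamma_s$ with $m_\lambda(\gamma_kK\setminus\mathcal E)$ as small as we wish.

Cover $B(o,k)$ by finitely many balls of radius $1/(2k)$ contained in $K$. By the lower bound in (5), we may choose $\gamma_k$ so that the image of each of these balls meets $\mathcal E$.

**Step 4: the limit.** Let $(\xi_k,t_k)$ witness $\gamma_k\in\Gamma_s$, and pass to a subsequence with $\xi_k\to\xi\in E$. Since $\gamma_k^{-1}g_{t_k}q(\xi_k)\to q_*$, we have $\gamma_k^{-1}[\lambda]\to[\lambda_*]$.

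Given $X$, Step 3 provides, for large $k$, a point $X_k$ within $1/k$ of $X$ such that $\gamma_kX_k=X(\eta_k,t_k')$ with $\eta_k\in E$. By (8), $t_k'\ge k$ and $i(\xi_k,\eta_k)\le e^{-2k}$. Thus $\eta_k\to\xi$ by (6). Uniform convergence on $E$ gives $\Phi_\lambda(\gamma_kX_k)\to L(q(\xi))$. ∎

## 4. Infinitesimal deformations of the identity

Let $B$ be the closed ball of radius $1$ about $o$, and put
$$D(f)=\max_{X\in B}d(X,f(X)).$$
By Vitali's theorem, holomorphic self-maps $f_j$ converge to the identity if and only if $D(f_j)\to0$. The next lemma uses an averaging argument of H. Cartan.

**Lemma 2.** *For each compact $K\subset\mathcal T$ there are $\delta,C>0$ such that $\sup_K|f-\mathrm{id}|\le C\,D(f)$ whenever $f\in\mathrm{Hol}(\mathcal T,\mathcal T)$ and $D(f)\le\delta$.*

*Proof.* Choose $r>0$ so that the closed Euclidean $r$-neighbourhood $K'$ of $K$ lies in $\mathcal T$. Choose $\delta$ so that $D(F)\le\delta$ implies $|F-\mathrm{id}|\le r$ and $\|dF-I\|\le\frac12$ on $K'$.

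We may assume $D(f)>0$. Put $l=\lfloor\delta/D(f)\rfloor$. Since $f$ does not increase $d$, we have $D(f^j)\le\delta$ for $j\le l$. So the average $A=\frac1l\sum_{j=0}^{l-1}f^j$ satisfies $\|dA-I\|\le\frac12$ on $K'$. For $X\in K$, the segment from $X$ to $f(X)$ lies in $K'$. Hence
$$\tfrac12|f(X)-X|\le|A(f(X))-A(X)|=\frac{|f^l(X)-X|}{l}\le\frac{2r}{\delta}D(f).\qquad∎$$

Let $\mathcal V$ be the set of holomorphic vector fields that are locally uniform limits
$$V=\lim_j\frac{f_j-\mathrm{id}}{\varepsilon_j},\qquad f_j\in\mathrm{Hol}(\mathcal T,\mathcal T),\quad \varepsilon_j\to0^+.$$
This set is invariant under positive scalars. Conjugating the $f_j$ shows that it is invariant under pullback by $\mathrm{Mod}$. Since $d$ is locally comparable to Euclidean distance, Lemma 2 gives
$$\sup_K|V|\le C_K\sup_B|V|\qquad(V\in\mathcal V).\tag{9}$$

For any holomorphic vector field $V$, define
$$H_V(q)=\langle V(\pi q),q\rangle,\qquad A^V_\lambda(X)=\frac{H_V(q_{\lambda,X})}{\mathrm{Ext}_\lambda(X)^2}.$$
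The function $H_V$ is holomorphic on the cotangent bundle and linear on its fibres.

**Lemma 3.** *If $0\ne V\in\mathcal V$, then for almost every $q\in\mathcal Q^1$ the function $A^V_{h(q)}(\pi g_tq)$ has a finite nonzero limit as $t\to\infty$.*

*Proof.* Put $\lambda=h(q)$, $X=\pi q$ and $Y=\pi g_tq$, with $t>0$. Then $q_{\lambda,Y}=e^{2t}g_tq$, so the function in question is $e^{-2t}H_V(g_tq)$. By (2),
$$\frac{\mathrm{Ext}_\lambda(f_j(Y))}{\mathrm{Ext}_\lambda(f_j(X))}\le e^{2t}=\frac{\mathrm{Ext}_\lambda(Y)}{\mathrm{Ext}_\lambda(X)}.$$
Take logarithms, subtract, divide by $\varepsilon_j$ and use (1). In the limit,
$$\mathrm{Re}\,H_V(g_tq)\le\mathrm{Re}\,H_V(q).$$

Apply this to every rotation of $q$. By (3), the holomorphic function $k(z)=H_V(q_z)$ satisfies
$$\mathrm{Re}\bigl(\bar z\,k(z)\bigr)\le(1-|z|^2)\,\mathrm{Re}\bigl(\bar z\,k(0)\bigr).$$
Equivalently, $k$ has the Berkson–Porta form
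$$k(z)=k(0)-\overline{k(0)}\,z^2+z\,p(z),\qquad \mathrm{Re}\,p\le0,$$
with $p$ holomorphic. In particular $k$ is a quotient of bounded holomorphic functions.

For almost every $q$ we have $k(0)\neq0$, and then $k$ has finite nonzero radial limits almost everywhere. Since $e^{-2t}/(1-\tanh^2t)\to\frac14$, the lemma follows from (3) and rotation invariance. ∎

**Lemma 4.** *If $V$ is a holomorphic vector field on $\mathcal T$ and $A^V_{\lambda_*}$ is constant, then $V=0$.*

*Proof.* Let $c$ be the constant. Fix $X$ and put $q=q_{\lambda_*,X}$, which is principal. Let $\omega=\sqrt q$ on the orientation double cover $\hat X$. The anti-invariant cohomology class $[\omega]\in H^1_-(\hat X,\mathbb C)$ gives holomorphic coordinates on the cotangent bundle near $q$. Put
$$J(\alpha,\beta)=\tfrac12\int_{\hat X}\alpha\wedge\beta,\qquad b=\mathrm{Im}[\omega].$$

Small changes of the real part of the periods preserve the horizontal foliation. So a nearby differential with coordinate $w=a+ib$, where $a$ is real, has horizontal foliation $\lambda_*$ and area $J(a,b)=J(w,b)$. The hypothesis says that
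$$H_V(w)=c\,J(w,b)^2\tag{10}$$
on the slice $\mathrm{Im}\,w=b$. This slice is maximally totally real, and both sides are holomorphic in $w$. Therefore (10) holds on a full neighbourhood of $q$.

Differentiate (10) along $q+s\varphi$, where $\varphi$ is any cotangent vector at $X$. The period coordinate has derivative $[\varphi/(2\omega)]$. Hence
$$\langle V(X),\varphi\rangle=c\,\|q\|\,J(\varphi/\omega,\mathrm{Im}\,\omega)=c\,\|q\|\int_X\varphi\,\frac{\bar q}{|q|}.$$
If $c=0$, this gives $V=0$. Otherwise the vector field
$$W(X)=\frac ic\,V(X)=i\,\mathrm{Ext}_{\lambda_*}(X)\left[\frac{\overline{q_{\lambda_*,X}}}{|q_{\lambda_*,X}|}\right]$$
is holomorphic. It equals $-2\,\mathrm{Ext}_{\lambda_*}^{1/2}\,\partial/\partial t_{\lambda_*}$, where $\partial/\partial t_{\lambda_*}$ is the horocyclic vector field of [MOP].

By (1), $\mathrm{Ext}_{\lambda_*}$ is constant along the trajectories of $W$. The Teichmüller norm of $W$ is $\mathrm{Ext}_{\lambda_*}$, so each trajectory has constant positive speed. Since $d$ is complete, the flow exists for all real time. It is a nontrivial one-parameter group of automorphisms, contradicting the discreteness of $\mathrm{Aut}(\mathcal T)$. ∎

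## 5. Proof of Theorem A

It suffices to treat the identity. Suppose that $f_j\to\mathrm{id}$ with $f_j\neq\mathrm{id}$. By Lemma 2 and Montel's theorem, a subsequence of $(f_j-\mathrm{id})/D(f_j)$ converges to some $V\in\mathcal V$. The normalization on $B$ ensures that $V\neq0$.

By Lemma 3, Proposition 1 applies to $\Phi_\lambda=A^V_\lambda$, with a set $G$ on which the limits are nonzero. We obtain $\lambda$, $\gamma_k$ and a limit $L\ne0$. Put
$$V_k=\frac{\gamma_k^*V}{\sup_B|\gamma_k^*V|}\in\mathcal V.$$
By (9), a subsequence converges locally uniformly to a holomorphic vector field $V_\infty\ne0$.

Choose positive multiples $\lambda_k$ of $\gamma_k^{-1}\lambda$ with $\lambda_k\to\lambda_*$. By equivariance and homogeneity, there are constants $r_k>0$ with
$$A^{V_k}_{\lambda_k}=r_k\,A^V_\lambda\circ\gamma_k.$$
For any $X$, take $X_k\to X$ as in Proposition 1. Then
$$A^{V_\infty}_{\lambda_*}(X)=\lim_k A^{V_k}_{\lambda_k}(X_k)=\lim_k r_k\,(L+o(1)).$$
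Since $L\ne0$, the sequence $r_k$ has a finite limit $r$, and the right side equals $rL$ for every $X$. Lemma 4 now gives $V_\infty=0$, a contradiction. ∎

Thus there is $\varepsilon>0$ such that no holomorphic self-map has $D(f)=\varepsilon$. By tautness we obtain the form used below:

$(\ast)$ *There is no sequence of holomorphic maps $F_k:B(o,R_k)\to\mathcal T$ with $R_k\to\infty$ and $D(F_k)\to\varepsilon$.*

## 6. Proofs of Theorems B and C

**Proof of Theorem B.** Let $f:\mathcal T'\to\mathcal T$ be proper and holomorphic. Both spaces are bounded domains in $\mathbb C^N$, so $f$ is a finite branched covering. Choose a linear function $\ell$ separating the points of one regular fibre, and put
$$\Delta(Y)=\prod_{i\ne j}\bigl(\ell(Z_i)-\ell(Z_j)\bigr),$$
where the $Z_i$ are the preimages of $Y$, listed with multiplicity. This function is bounded, holomorphic and not identically zero. The map $f$ is unbranched over $\{\Delta\ne0\}$.

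By Proposition 1, there are $\gamma_k$ such that $\Delta\circ\gamma_k$ tends to a nonzero constant. So $f_k=\gamma_k^{-1}\circ f$ is unbranched over balls $B(o,R_k)$ with $R_k\to\infty$. These balls are simply connected, so there are holomorphic maps
$$s_k:B(o,R_k)\to\mathcal T',\qquad f_k\circ s_k=\mathrm{id}.$$
The Schwarz lemma, applied on the Teichmüller discs through $o$, bounds the diameter of $s_k(B)$ independently of $k$.

We claim that the hyperbolic systole of $s_k(o)$ is bounded below. Otherwise, along a subsequence, there are curves whose lengths tend to zero uniformly on $s_k(B)$. Their collars have moduli tending to infinity. So the Dehn twists $\tau_k$ about them move the points of $s_k(B)$ by at most $\delta_k$, where $\delta_k\to0$. Put
$$F_{k,j}=f_k\circ\tau_k^j\circ s_k.$$
Then $D(F_{k,0})=0$ and $|D(F_{k,j+1})-D(F_{k,j})|\le\delta_k$. Since $f_k$ is proper, $D(F_{k,j})\to\infty$ as $j\to\infty$. We can therefore choose $j_k$ with $D(F_{k,j_k})\to\varepsilon$. This contradicts $(\ast)$ and proves the claim.

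By Mumford's compactness theorem, we may precompose $f_k$ with mapping classes, and change $s_k$ accordingly, so that $s_k(o)$ stays in a compact set. Along a subsequence, $f_k\to F:\mathcal T'\to\mathcal T$ and $s_k\to S:\mathcal T\to\mathcal T'$, with $F\circ S=\mathrm{id}$.

Thus $f_k\circ S\to\mathrm{id}$, and Theorem A gives $f_k\circ S=\mathrm{id}$ for large $k$. Then $S\circ f_k$ is the identity on the open set $S(\mathcal T)$, hence on all of $\mathcal T'$. So $f_k$, and therefore $f$, is biholomorphic. ∎

**Proof of Theorem C.** Let $\phi:\mathcal T\to\Omega$ be a biholomorphism. It has a limit along almost every ray, and this limit lies in $\partial\Omega$.

Suppose that a positive-measure set of rays converge to graph points. Proposition 1 gives $\gamma_k$ such that $\phi_k=\phi\circ\gamma_k$ converges locally uniformly to a graph point $p$. There are a neighbourhood $U$ of $p$ and a vector $e$ with
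$$(\overline\Omega\cap U)+se\subset\Omega\qquad(0<s\le1).$$
So the maps $F_{k,s}=\phi_k^{-1}(\phi_k+se)$, for $0\le s\le1$, are defined on balls $B(o,R_k)$ with $R_k\to\infty$.

The number $D(F_{k,s})$ is continuous in $s$ and vanishes at $s=0$. Also $D(F_{k,1})\to\infty$, because $\phi_k(o)\to p\in\partial\Omega$ while $\phi_k(o)+e\to p+e\in\Omega$. Hence $D(F_{k,s_k})=\varepsilon$ for some $s_k$ when $k$ is large. This contradicts $(\ast)$. ∎

## 7. Proof of Theorem D

This section is independent of §§3–6. Let $\mathbb H$ be the upper half-plane.

### A horoball inequality

Retractions onto Teichmüller discs were studied through polydiscs in [M, GM]. We use an infinite-dimensional polydisc and prove an abstract form of the Reich–Strebel inequality. Put
$$\mathcal H=\{\Lambda\in L^\infty:\operatorname{ess\,inf}\mathrm{Im}\,\Lambda>0\}.$$

**Lemma 5.** *Let $\Psi:\mathcal H\to\mathbb H$ be holomorphic, with $\Psi(\tau)=\tau$ for constants $\tau\in\mathbb H$. Then $M=d\Psi_\tau$ is a positive functional independent of $\tau$, and*
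$$\frac1{\mathrm{Im}\,\Psi(\Lambda)}\le M\Bigl(\frac1{\mathrm{Im}\,\Lambda}\Bigr).$$

*Proof.* By the Schwarz lemma, $\|d\Psi_\tau\|\le1=d\Psi_\tau(1)$, so $d\Psi_\tau$ is positive. On each real function its value is real and holomorphic in $\tau$, hence constant.

Comparing $\Lambda$ with the constant $iT$ by Schwarz–Pick, and letting $T\to\infty$, gives
$$\mathrm{Im}\,\Psi(\Lambda)\ge\operatorname{ess\,inf}\mathrm{Im}\,\Lambda.\tag{11}$$

We also use a consequence of the Nevanlinna representation. If $k$ is holomorphic on $\mathbb H$ with $\mathrm{Im}\,k\ge0$, then $\mathrm{Im}\,k(iT)/T$ is nonincreasing, and $k(iT)/(iT)$ has a real limit as $T\to\infty$.

Let $b\in L^\infty$ be real with $b\ge\delta>0$. By (11), this fact applies to $k(\zeta)=\Psi(i\delta+\zeta(b-\delta))-i\delta$. Here $k(0)=0$ and $k'(0)=M(b)-\delta$, so
$$\mathrm{Im}\,\Psi(ib)\le M(b).$$
The map $-1/\Psi(-1/\Lambda)$ satisfies the same hypotheses, with the same $M$. Applying the last inequality to it gives
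$$\mathrm{Im}\bigl(-1/\Psi(iTb)\bigr)\le M(1/b)/T.\tag{12}$$

Now write $\Lambda=a+ib$. The quotient $\Psi(a+iTb)/(iT)$ tends to a real number $l\le\mathrm{Im}\,\Psi(\Lambda)$, and $l>0$ by (11). The hyperbolic distance between $\Psi(a+iTb)$ and $\Psi(iTb)$ tends to zero. So $\Psi(iTb)/(iT)\to l$ as well, and (12) gives $1/l\le M(1/b)$. ∎

Let $q=(dx+i\,dy)^2$ be a nonzero integrable holomorphic quadratic differential on a surface $Y$. Call a holomorphic map $F:\mathcal T(Y)\to\mathbb H$ a *retraction for $q$* if it takes the value $\tau$ at the conformal structure $|dx+\tau\,dy|$, for every $\tau\in\mathbb H$. If the Carathéodory and Teichmüller metrics agree, every $q$ has a retraction [LM, §2].

Given a retraction, Lemma 5 applies to $\Psi(\Lambda)=F(|dx+\Lambda\,dy|)$. In this case $M(g)=dF_Y\bigl(\frac i2\,g\,\bar q/|q|\bigr)$.

The derivative of the Bers embedding is an integral operator whose kernel is holomorphic in the integration variable. So, on compactly supported Beltrami differentials, $dF_Y$ is integration against a holomorphic quadratic differential $\varphi$. Positivity of $M$ makes the meromorphic function $i\varphi/(2q)$ nonnegative, hence a constant $c\ge0$. Thus, for compactly supported $g$ and $\mu$,
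$$M(g)=c\int g\,|q|,\qquad dF_Y(\mu)=-2ic\int\mu\,q.\tag{13}$$

### The example

Each of the seven surfaces is a bounded plane domain $X$ whose boundary consists of finitely many circles and points. Use the coordinate $\zeta$, and normalize so that $X$ contains the closed unit disc. Consider holomorphic functions
$$f(\zeta)=\zeta+\sum_{k\ge2}b_k\zeta^{1-k}\qquad(|\zeta|>\tfrac12)$$
with $\sup|f-\zeta|$ small. Form $X_f$ by removing the unit disc from $X$ and gluing in, along $f$, the interior of the curve $f(\{|\zeta|=1\})$. Cutting off $f-\zeta$ inside the unit disc gives a marking whose Beltrami coefficient is holomorphic in $f$. So $f\mapsto X_f\in\mathcal T(X)$ is holomorphic.

For small $\alpha$, let
$$p_\alpha(z)=(z+2\alpha)^3(z-3\alpha)^2=z^5-15\alpha^2z^3-10\alpha^3z^2+\cdots,$$
and let $f_\alpha$ be the inverse of $p_\alpha^{1/5}$ near infinity. Its coefficient $b_k$ is a constant multiple of $\alpha^k$, with
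$$b_2=3\alpha^2,\qquad b_3=2\alpha^3.$$
On $X_\alpha=X_{f_\alpha}$ put $q_\alpha=du^2$, where $u^2=\zeta^5$ outside the glued disc and $u^2=p_\alpha(z)$ inside it. Inside,
$$q_\alpha=\tfrac{25}4(z-\alpha)^2(z+2\alpha)\,dz^2.$$
The critical values of $p_\alpha$ are $0$ and $108\alpha^5$.

Fix a small $\alpha_0\ne0$, and suppose that $F$ is a retraction for $q_{\alpha_0}$. We derive a contradiction in two steps.

**Step 1: $F$ is a retraction for $q_\alpha$ for all $\alpha$ near $\alpha_0$.** Choose $u_0$ with $u_0^2=108\alpha_0^5$, and parametrize nearby $\alpha$ by $108\alpha^5=(u_0+t)^2$. Let $\chi(u)$ be a smooth real function, equal to $1$ near $u_0$ and supported in a small disc about $u_0$.

For small $t$, the map $u\mapsto u+t\chi(u)$ moves the nonzero critical value of $p_{\alpha_0}$ to that of $p_\alpha$. It therefore lifts to a marking-preserving quasiconformal map $X_{\alpha_0}\to X_\alpha$. So $X_\alpha$ is the structure $|dx+\Lambda\,dy|$ on $X_{\alpha_0}$, where
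$$\Lambda=\frac{i+t\chi_y}{1+t\chi_x},\qquad \frac1{\mathrm{Im}\,\Lambda}=\frac{|1+t\chi_x|^2}{1+\chi_x\mathrm{Re}\,t+\chi_y\mathrm{Im}\,t}.$$
By (13), $M(\chi_x)=M(\chi_y)=0$. Consider the holomorphic function
$$G(t)=\frac{i-F(X_\alpha)}{i+F(X_\alpha)}.$$

For real $t$ we have $1/\mathrm{Im}\,\Lambda=1+t\chi_x$. Lemma 5 gives $\mathrm{Im}\,F(X_\alpha)\ge1$, and hence $\mathrm{Re}\,G(t)\le0$. Replacing $u$ by $e^{-i\theta}u$, and renormalizing the retraction, replaces $t$ by $e^{-i\theta}t$ and $G$ by $e^{-2i\theta}G$. Therefore
$$\mathrm{Re}\bigl(G(t)/t^2\bigr)\le0\quad\text{for all small }t\neq0.\tag{14}$$
In particular $G(t)=at^2+O(t^3)$ for some $a$, and
$$\mathrm{Im}\,F(X_\alpha)=1-2\,\mathrm{Re}(at^2)+O(|t|^3).$$

For complex $t$, the terms of $1/\mathrm{Im}\,\Lambda$ that are linear in $t,\bar t$ are annihilated by $M$. The remainder is $O(|t|^2|\nabla\chi|^2)$. So Lemma 5 gives
$$|a|\le C\int|\nabla\chi|^2,$$
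with $C$ independent of $\chi$. The number $a$ does not depend on $\chi$, and the integral can be made arbitrarily small because a point has zero capacity. Thus $a=0$. By (14) and the maximum principle, $G\equiv0$.

The same argument applies to the flat coordinate $x+\tau y$, with retraction $(F-\mathrm{Re}\,\tau)/\mathrm{Im}\,\tau$. So, for $\alpha$ near $\alpha_0$ and $\tau$ near $i$, the map $F$ takes the value $\tau$ at the point $\tau$ of the Teichmüller disc of $q_\alpha$. By the identity theorem this holds for all $\tau\in\mathbb H$.

**Step 2: the mixed partial derivatives of $F$ disagree.** By Step 1, formula (13) holds at $X_\alpha$, with a constant $c(\alpha)\ge0$.

We claim that $c(\alpha)>0$. The coefficient $\mu=\bar q_\alpha/|q_\alpha|$ is real-analytic across the boundary circles and punctures. By Cauchy–Kovalevskaya and a cutoff, there is a smooth vector field $\xi$ that vanishes on them and satisfies $\bar\partial\xi=\mu$ near them. Then $\mu-\bar\partial\xi$ is compactly supported and represents the same tangent vector as $\mu$. Since $dF(\mu)\ne0$, the claim follows.

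Put $\mathcal F(f)=F(X_f)$. By (13) and Stokes' theorem,
$$d\mathcal F_{f_\alpha}(\dot f)=\frac{\kappa(\alpha)}{2\pi i}\oint_{|\zeta|=1}\frac{\zeta^3\dot f(\zeta)}{f_\alpha'(\zeta)}\,d\zeta,$$
where $\kappa(\alpha)$ is a fixed nonzero multiple of $c(\alpha)$. Since $1/f'=1+b_2\zeta^{-2}+2b_3\zeta^{-3}+\cdots$, at $f_\alpha$ we have
$$\frac{\partial\mathcal F}{\partial b_5}=\kappa,\qquad \frac{\partial\mathcal F}{\partial b_3}=\kappa\,b_2,\qquad \frac{\partial\mathcal F}{\partial b_2}=2\kappa\,b_3.$$

The first identity shows that $\kappa$ is holomorphic in $\alpha$. It has constant argument, so it is a nonzero constant. By analytic continuation, the other two identities hold near $\alpha=0$.

Let $s$ be the value of $\partial^2\mathcal F/\partial b_2\,\partial b_3$ at $f=\mathrm{id}$. Recall that
$$f_\alpha=\zeta+3\alpha^2\zeta^{-1}+2\alpha^3\zeta^{-2}+O(\alpha^4).$$
The coefficient of $\alpha^2$ in the second identity gives $s=\kappa$. The coefficient of $\alpha^3$ in the third gives $s=2\kappa$. This is impossible, because $\kappa\ne0$.

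So $q_{\alpha_0}$ has no retraction, and the two metrics differ on $\mathcal T(X)$. Together with [LM, Theorem 1.1], this proves Theorem D. ∎

## References

[EK] C. Earle, I. Kra, *On holomorphic mappings between Teichmüller spaces*, in Contributions to Analysis, Academic Press, 1974.

[GaM] F. Gardiner, H. Masur, *Extremal length geometry of Teichmüller space*, Complex Variables 16 (1991).

[GM] D. Gekhtman, V. Markovic, *Classifying complex geodesics for the Carathéodory metric on low-dimensional Teichmüller spaces*, arXiv:1711.04722.

[GS] S. Gupta, H. Seshadri, *On domains biholomorphic to Teichmüller spaces*, arXiv:1701.06860.

[HM] J. Hubbard, H. Masur, *Quadratic differentials and foliations*, Acta Math. 142 (1979).

[K1] S. Krushkal, *Holomorphic contractibility of Teichmüller spaces*, arXiv:1701.08210.

[K2] S. Krushkal, *On holomorphic contractibility of Teichmüller spaces*, arXiv:2104.00579.

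[K3] S. Krushkal, *All Teichmüller spaces are not starlike*, arXiv:2407.18239.

[LM] Y. Lin, V. Markovic, *Carathéodory metrics on Teichmüller spaces*, arXiv:2603.21037.

[LPW] J. Liu, X. Pu, L. Wang, *Local convexity obstructions for bounded realizations of Teichmüller space*, arXiv:2611.04653.

[M] V. Markovic, *Carathéodory's metrics on Teichmüller spaces and L-shaped pillowcases*, Duke Math. J. 167 (2018).

[Ma] H. Masur, *Interval exchange transformations and measured foliations*, Ann. of Math. 115 (1982).

[MOP] H. Miyachi, K. Ohshika, A. Papadopoulos, *The horocyclic metrics on Teichmüller spaces*, Ann. Inst. Fourier, to appear.

[R] H. Royden, *Automorphisms and isometries of Teichmüller space*, Ann. of Math. Studies 66 (1971).

[V] W. Veech, *The Teichmüller geodesic flow*, Ann. of Math. 124 (1986).
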